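\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Ot}{\widetilde O}
\newcommand{\F}{\mathbb F}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\eps}{\varepsilon}

\title{Tight Inapproximability for Connected Min-Max Multiway Cut\\ and Minimum Label Path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A connected multiway cut of a graph with $t$ terminals divides the vertices into $t$ connected parts, one for each terminal. The min-max problem asks to make the largest boundary of a part as small as possible. Atalig, Chrobak, Kolman and Tiwary gave an $\Ot(\sqrt t)$-approximation and applied it to spanning tree congestion. We show that their exponent is optimal: for every fixed $\eps>0$, approximation within $t^{1/2-\eps}$ is NP-hard.

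The main step concerns a more basic problem. In an undirected graph whose edges carry $L$ labels, it is NP-hard to approximate within $L^{1-\eps}$ the least number of labels on a path between two given vertices. The same bound follows for the minimum satisfying assignment of a monotone circuit with $L$ inputs. Polynomial-factor NP-hardness follows for Horn deletion, target set selection and secluded path. The reductions are deterministic and do not use the PCP theorem.
\end{abstract}

\section{Introduction}\label{sec:intro}
Let $G$ be a connected graph with $n$ vertices, of which $t$ are terminals. A \emph{connected multiway cut} is a partition of $V(G)$ in which every part induces a connected subgraph and contains exactly one terminal. Its \emph{cost} is the largest total weight of the edges leaving one part. The \emph{connected min-max multiway cut} problem asks for the minimum cost $\OPT(G)$.

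Kolman and Tiwary~\cite{KT} introduced the problem because of its relation to spanning tree congestion: deleting a vertex from a spanning tree of low congestion leaves connected parts with small boundaries. They proved it NP-hard; for algorithms on trees see also~\cite{ACKMT}. Atalig, Chrobak, Kolman and Tiwary~\cite{ACKT} found a randomized $\Ot(\sqrt t)$-approximation, where $\Ot$ suppresses powers of $\log n$. They used it in one of the first sublinear approximations for spanning tree congestion; another is due to Hershkowitz and Huang~\cite{HH}. If the parts may be disconnected, the ratio drops to $O(\sqrt{\log n\log t})$~\cite{BFK}. These results leave open whether the connected problem also has a polylogarithmic approximation.

In the \emph{minimum label path} problem~\cite{CDKM,HMS}, every edge of an undirected graph has one of $L$ labels, and we seek a path between two given vertices with the fewest distinct labels. It is a special case of \emph{minimum monotone satisfying assignment}~\cite{ABMP,DS}, where a circuit of AND and OR gates is to be satisfied with the fewest true inputs. For inputs of size $I$, the strongest NP-hardness factor known to us for either problem is $I^{1/(\log\log I)^{O(1)}}$. It combines the reduction of Dinur and Safra~\cite{DS} with the PCP of Dinur, Harsha and Kindler~\cite{DHK}; see~\cite{Hirahara}. A polynomial factor would follow along this route from the sliding scale conjecture. Umans~\cite{Umans} used dispersers to obtain a polynomial factor for a variant in which only the accepted set, and not the circuit, must be monotone. Polynomial factors were also announced recently for the closest vector and nearest codeword problems~\cite{OpenAI}; we know of no reduction from those problems to the ones studied here.

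\paragraph{Our results.}
Section~\ref{sec:simple} reduces label paths to connected cuts. As a first application, it shows that no algorithm with running time $f(t)\,n^{O(1)}$ has ratio $o(\sqrt t)$, unless $\mathsf{FPT}=\mathsf{W[1]}$. Section~\ref{sec:main} then proves the result on which all our NP-hardness bounds rest.

\begin{theorem}\label{thm:label}
For every fixed $0<\eps<1/2$, it is NP-hard to distinguish instances of minimum label path with optimum at most $L^{\eps}$ from instances with optimum greater than $L^{1-\eps}$. This holds for instances whose size is bounded by a polynomial in $L$.
\end{theorem}

Every path is an $L$-approximation, so the exponent is optimal. In Section~\ref{sec:hardness} we combine the two reductions and match the exponent of the algorithm in~\cite{ACKT}.

\begin{theorem}\label{thm:cut}
For every fixed $0<\eps<1/2$, it is NP-hard to approximate connected min-max multiway cut within $t^{1/2-\eps}$. This holds for simple unweighted graphs in which $n$ is bounded by a polynomial in $t$.
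\end{theorem}

Since $n$ is polynomial in $t$, the theorem also excludes every ratio $\Ot(t^{1/2-\eps})$, and the ratio $n^\gamma$ for some absolute constant $\gamma>0$.

Theorem~\ref{thm:label} has further consequences by standard reductions, which are given with the problem definitions in Appendix~\ref{app:cor}.

\begin{corollary}\label{cor:others}
For every fixed $\eps>0$, the minimum satisfying assignment of a monotone circuit with $L$ inputs is NP-hard to approximate within $L^{1-\eps}$. For some absolute constant $\gamma>0$, minimum Horn deletion, target set selection and secluded path are NP-hard to approximate within $I^\gamma$, where $I$ is the input size.
\end{corollary}

The last three problems were shown hard within $2^{\log^{1-\eps}I}$ in~\cite{KSTW}, \cite{Chen} and~\cite{CJPP}, respectively. For target set selection, a polynomial factor was known under a conjecture on planted dense subgraphs~\cite{CNW}. We do not optimize $\gamma$. We also claim no polynomial factor for monotone \emph{formulas} or for Label Cover.

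\paragraph{Sketch of the reductions.}
The reduction to connected cuts starts with a clique that must be shared by many parts in any cut of cost at most $B$. To reach their terminals, most of these parts have to cross a long array of copies of the labelled graph. Each label has a heavy path, its \emph{spine}, that starts at a special terminal $o$. Every occurrence of the label is tied to the spine by a light edge. The part of $o$ can give up at most $B$ spines, and it pays whenever a crossing part uses any other label. A cheap cut therefore yields a small set of labels that nearly suffices for a path. The construction has $\Theta(B^2)$ terminals. To reach the exponent $1/2$, we need instances whose optimum is either at most $B^\eps$ or more than $B$.

We obtain such instances directly from 3SAT. The labels are the symbols of an additive code. Any $B$ labels agree noticeably with the encodings of at most $B$ assignments, which we call \emph{popular}. A path builds an assignment by changing one variable at a time. Its vertices remember only a fingerprint, made of a constant number of code symbols, and the path must use these symbols as labels. Exponentially many assignments may share a fingerprint. However, the first unpopular assignment on a path is a starting point or a neighbor of a popular one, and there are only polynomially many of these. A random choice of fingerprint exposes all of them at once. The path thus stays among the popular assignments, where fingerprints are unique.

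Three ingredients come from earlier work. The code is that of Parvaresh and Vardy~\cite{PV}, with the analysis of Guruswami, Umans and Vadhan~\cite{GUV}. Naming the members of an unknown small set by hash values inside a monotone circuit is an idea of Marx~\cite{Marx}. Extending candidates one bit at a time while keeping their list short is familiar from~\cite{GL,KM}.

\paragraph{Preliminaries.}
Write $[R]=\{1,\ldots,R\}$. For $A\subseteq V(G)$, the \emph{boundary} $b_G(A)$ is the total weight of the edges with exactly one end in $A$.

A \emph{network} is an undirected graph with two distinct \emph{poles}, in which every edge has one label from a set $\Lambda$. A \emph{route} is a simple path between the poles. A set $S\subseteq\Lambda$ \emph{opens} the network if all labels of some route belong to $S$. Networks are composed in series and in parallel by identifying poles in the usual way. A set opens a series composition if and only if it opens every member. It opens a parallel composition if and only if it opens some member.

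For positive integers $K$ and $B$, a \emph{$(K,B)$-system} is a list of networks $N_1,\ldots,N_M$ over a common label set $\Lambda$ with $|\Lambda|>B$. We distinguish two kinds of systems.
\begin{description}
\item[YES:] There are routes $P_1,\ldots,P_M$ in $N_1,\ldots,N_M$ that have at most $K$ edges each and use at most $K$ distinct labels in total.
\item[NO:] Every set of at most $B$ labels opens at most $M/2$ of the networks.
\end{description}
We may add to each network, in parallel, a path carrying all labels of $\Lambda$, and then delete the components that contain no pole. This preserves both conditions, because $|\Lambda|>B$. Whenever a system is used, we therefore assume that each of its networks is connected and contains every label.

\section{A simple lower bound of order $\sqrt t$}\label{sec:simple}
Both of our lower bounds for connected cuts use the following reduction.

\begin{theorem}\label{thm:reduction}
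Given a $(K,B)$-system, one can construct, in time polynomial in its size and in $B$, a positive integer $W$ and a connected simple unweighted graph $G'$ with $t=20B^2+2B+3$ terminals such that
\[
\begin{array}{ll}
\text{YES:}&\OPT(G')\le 6KW,\\
\text{NO:}&\OPT(G')>BW.
\end{array}
\]
\end{theorem}

We first build a graph $G$ with nonnegative rational weights. Edges of weight zero count for connectivity like all other edges. Put $R=20B^2$, and let $N$ be the series composition of $N_1,\ldots,N_M$. Subdivide each edge of $N$ by a new vertex, called a \emph{gate}, which inherits the label of the edge. Call the result $N'$. The graph $G$ has four kinds of edges.
\begin{enumerate}
\item \emph{The array.} Take vertices $u_{ij}$ for $0\le i\le R$ and $j\in[R]$. For all $i,j\in[R]$, insert a copy $N'_{ij}$ of $N'$ with poles $u_{i-1,j}$ and $u_{ij}$. We say that this copy lies in \emph{stage} $i$ and \emph{lane} $j$. Its edges have weight $0$.
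\item \emph{The clique.} Join every two vertices of $U=\{u_{0j}:j\in[R]\}$ by an edge of weight $1/R$.
\item \emph{The spines.} Add a vertex $o$. For each $\lambda\in\Lambda$, add a path $o,z_{\lambda1},\ldots,z_{\lambda R}$ with edges of weight $1$, called the spine of $\lambda$.
\item \emph{The ties.} Join each gate with label $\lambda$ in stage $i$ to $z_{\lambda i}$ by an edge of weight $1/(RM)$.
\end{enumerate}
The terminals are $o$, the lane ends $u_{Rj}$ for $j\in[R]$, and the clique vertices $u_{0j}$ for $j\le 2B+2$. Their number is $t=R+2B+3\le25B^2$.

\subsection{Analysis of the construction}
\begin{lemma}\label{lem:yes}
If the system is a YES system, then $\OPT(G)\le5K$.
\end{lemma}
\begin{proof}
Concatenate $P_1,\ldots,P_M$ into a route $P$ of $N$, and let $S$ be its set of labels. Then $|S|\le K$ and $P$ has at most $KM$ edges. Call a vertex of the array \emph{used} if it lies on the copy of $P$ in some $N'_{ij}$. The used vertices of lane $j$ form a path from $u_{0j}$ to $u_{Rj}$.

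Each terminal in $U$ forms a part by itself. The part $A_j$ of $u_{Rj}$ receives all other used vertices of lane $j$. It also receives $z_{\lambda j}$ for every $\lambda\in S$; this vertex is tied to a used gate of $N'_{jj}$. The part $C$ of $o$ receives the spines of all labels outside $S$. Next, each unused gate joins the part of the spine vertex to which it is tied. Each remaining vertex has an adjacent gate and joins the part of one such gate. All parts are connected, and each has one terminal.

A tie is cut only if its gate is used, and then neither of its ends is in $C$. So the only edges of positive weight leaving $C$ are the edges $oz_{\lambda1}$ with $\lambda\in S$, and $b_G(C)\le K$. A singleton part in $U$ has boundary less than $1$.

For $A_j$, the clique contributes less than $1$ and the spines contribute at most $2K$. A tie leaving $A_j$ has a used gate in lane $j$ or in stage $j$. There are at most $2R\cdot KM$ such ties, of total weight at most $2K$. Hence $b_G(A_j)\le4K+1\le5K$.
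\end{proof}

\begin{lemma}\label{lem:clique}
In a connected multiway cut of $G$ of cost at most $B$, at least $5B$ parts contain both a vertex of $U$ and a lane end.
\end{lemma}
\begin{proof}
Suppose that a part contains $a$ vertices of $U$. The clique edges alone give
\[
B\ge\frac{a(R-a)}R\ge\frac12\min\{a,R-a\}.
\]
The part contains at most one of the $2B+2$ terminals in $U$, so $R-a>2B$. It follows that $a\le2B$. Thus at least $R/(2B)=10B$ parts meet $U$. Only $2B+3\le5B$ terminals are not lane ends.
\end{proof}

\begin{lemma}\label{lem:no}
If the system is a NO system, then $\OPT(G)>B$.
\end{lemma}
\begin{proof}
Suppose that some connected multiway cut has cost at most $B$. Let $C$ be the part of $o$, and let $S$ be the set of labels whose spine is not contained in $C$. Each of these spines contributes at least $1$ to $b_G(C)$, so $|S|\le B$. By the NO condition,
\begin{equation}\label{eq:many}
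\text{every route of $N'$ has at least $M/2$ gates with labels outside $S$.}
\end{equation}

Fix a stage $i$ and put $Z_i=\{z_{\lambda i}:\lambda\in\Lambda\}$. At most $B$ vertices of $Z_i$ lie outside $C$. The parts counted in Lemma~\ref{lem:clique} are different from $C$, so at least $4B$ of them avoid $Z_i\cup\{o\}$. Let $A$ be one of these.

The vertices of $G-(Z_i\cup\{o\})$ fall into three classes. The \emph{left} class consists of $U$, the stages before $i$, and the sets $Z_{i'}$ with $i'<i$. The \emph{right} class consists of the lane ends, the stages after $i$, and the sets $Z_{i'}$ with $i'>i$. The third class consists of the non-pole vertices of $N'_{i1},\ldots,N'_{iR}$. In this graph no edge joins left to right, and a non-pole vertex of $N'_{ij}$ has neighbors only in $N'_{ij}$.

The part $A$ is connected and meets both the left and the right class. It therefore contains a route of some $N'_{ij}$. By~\eqref{eq:many}, it contains at least $M/2$ gates of stage $i$ whose ties end in $C$. Different pairs $(i,A)$ give different gates, so
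\[
b_G(C)\ge R\cdot4B\cdot\frac M2\cdot\frac1{RM}=2B,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Raise every zero weight of $G$ to $1/|E(G)|$. No boundary decreases, and none increases by more than $1$. By Lemmas~\ref{lem:yes} and~\ref{lem:no}, the optimum is now at most $6K$ for a YES system and more than $B$ for a NO system. Multiply all weights by $W=RM\,|E(G)|$. They become polynomially bounded positive integers. Obtain $G'$ by replacing each edge of weight $w$ with $w$ paths of length two, each with a new midpoint.

This replacement preserves the optimum. A connected multiway cut of the weighted graph extends to $G'$ at the same cost if each midpoint joins the part of one of its neighbors. Conversely, delete the midpoints from a connected multiway cut of $G'$. Each part keeps its terminal and is connected in the weighted graph. If it contains exactly one end of an edge of weight $w$, then each of the $w$ replacing paths contributed to its boundary in $G'$. So its boundary has not increased.
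\end{proof}

\subsection{Few terminals}
Marx's hashing construction~\cite{Marx} supplies systems in which $B$ is arbitrarily large compared with $K$.

\begin{theorem}\label{thm:fpt}
Let $\rho$ and $f$ be computable functions with $\rho(t)=o(\sqrt t)$. Unless $\mathsf{FPT}=\mathsf{W[1]}$, connected min-max multiway cut has no $\rho(t)$-approximation running in time $f(t)\,n^{O(1)}$.
\end{theorem}
\begin{proof}
Given a graph $Q$ whose vertices have colors in $[k]$, deciding whether it has a clique with one vertex of each color is $\mathsf{W[1]}$-hard with parameter $k\ge2$~\cite{FHRV}. Put $K=k^2$. Let $B$ be the least positive integer with $\rho(20B^2+2B+3)<B/(6K)$; it is computable from $k$. Add isolated vertices so that $|V(Q)|>B$, and take $\Lambda=V(Q)$.

Take a family of polynomially many maps $\sigma:V(Q)\to[B^2]$ such that any two vertices collide under at most a $1/B^2$ fraction of the maps~\cite{CW}. For each $\sigma$, define $N_\sigma$ as the parallel composition, over $a\in[B^2]^k$, of the series composition, over $1\le i<j\le k$, of the following network. For every edge $vv'$ of $Q$ whose ends have colors $i,j$ and hash values $a_i,a_j$, it has a two-edge path between the poles, labelled $v$ and $v'$.

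The vertices of a multicolored clique open every $N_\sigma$ by a route with $k(k-1)$ edges, so a clique gives a YES system. Conversely, let $|S|\le B$. At least half of the maps $\sigma$ are injective on $S$. Suppose that $S$ opens $N_\sigma$ for such a map. Then each $a_i$ on the route identifies a single vertex of $S$, and these vertices form a multicolored clique. So the absence of a clique gives a NO system.

The system has size $B^{2k}\cdot\operatorname{poly}(B,k,|V(Q)|)$. By Theorem~\ref{thm:reduction}, the assumed algorithm would decide the clique problem in FPT time.
\end{proof}

Two features of this proof keep it from giving NP-hardness.

\emph{Choosing the labels.} Each label is a piece of the witness. For a long witness and polynomially many labels, the pieces have logarithmic length, and two choices for each piece already allow exponentially many witnesses. The next section uses code symbols as labels. A small set of labels then supports only a few witnesses.

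\emph{Remembering the witness.} The network branches over the names of all $k$ pieces at once, which costs $B^{2k}$. The next construction remembers a constant number of symbols and updates them along the path.

\section{An $L^{1-\eps}$ Gap Via List Recovery}\label{sec:main}
We prove the following stronger form of Theorem~\ref{thm:label}.

\begin{theorem}\label{thm:system}
Fix $0<\eps<1/2$. There is a deterministic polynomial-time algorithm that maps a 3-CNF formula $\varphi$ to a $(K,B)$-system with $L$ labels, where $K\le L^\eps$ and $B\ge L^{1-\eps}$. It is a YES system if $\varphi$ is satisfiable and a NO system otherwise. Its size is bounded by a polynomial in $L$, and $B$ is at least the number of variables of $\varphi$.
\end{theorem}

Fix an integer $d\ge3/\eps$; in particular $d>6$. Let $\varphi$ have $p$ variables and $m$ clauses. By adding unused variables, assume that $p\ge\max\{m,d\}$. Let $\theta$ be the least power of two with $\theta\ge p^2$, and set
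\begin{equation}\label{eq:parameters}
q=\theta^{d},\qquad h=\theta^{d-2},\qquad s=d^2,\qquad
K=\theta^{d+1},\qquad B=\theta^{d^2-3d}.
\end{equation}
The label set is $\Lambda=\F_q^d$, so $L=\theta^{d^2}$. We have
\begin{equation}\label{eq:relations}
K\le L^{3/d}\le L^\eps,\qquad
B=L^{1-3/d}\ge L^{1-\eps},\qquad
p\le B<h^d<L,\qquad
pdh\le q/\theta.
\end{equation}
Assignments are vectors in $\F_2^p$, and $e_1,\ldots,e_p$ are the unit vectors.

\subsection{Construction of the Labels}
Let $E(Y)\in\F_q[Y]$ be irreducible of degree $p$. In characteristic two, the field and this polynomial can be constructed deterministically in time polynomial in $p$ and $\log q$~\cite{Shoup}. For $w\in\F_2^p$, define
\[
f_w(Y)=\sum_{i=1}^p w_iY^{i-1},\qquad
f_{w,j}=f_w^{\,h^j}\bmod E\quad(0\le j<d).
\]
These polynomials have degree less than $p$, and $f_{w,0}=f_w$. The \emph{symbol} of $w$ at $r\in\F_q$ is the label
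\[
H_r(w)=\bigl(f_{w,0}(r),\ldots,f_{w,d-1}(r)\bigr).
\]
Since $h$ is a power of the characteristic,
\begin{equation}\label{eq:additive}
H_r(w+w')=H_r(w)+H_r(w').
\end{equation}
This way of making the Parvaresh--Vardy code additive appears in~\cite{Cheraghchi}.

For $S\subseteq\Lambda$, call $w$ \emph{popular} if $H_r(w)\in S$ for more than $q/\theta$ values of $r$. Let $\Pi(S)$ be the set of popular assignments. The next lemma is the argument of~\cite{PV,GUV} in the form that we need.

\begin{lemma}[Few popular assignments]\label{lem:list}
If $|S|<h^d$, then $|\Pi(S)|\le|S|$.
\end{lemma}
\begin{proof}
Write each integer $0\le k\le|S|$ in base $h$, as $k=\sum_{j<d}k_jh^j$. Consider the polynomials
\[
Q(X_0,\ldots,X_{d-1})=\sum_{k=0}^{|S|}c_k\prod_{j<d}X_j^{k_j},\qquad c_k\in\F_q.
\]
Vanishing on $S$ imposes $|S|$ homogeneous linear conditions on $|S|+1$ coefficients. Fix a nonzero solution.

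Let $w$ be popular. The polynomial $Q(f_{w,0}(Y),\ldots,f_{w,d-1}(Y))$ has degree less than $pdh\le q/\theta$ and has more than $q/\theta$ roots. It is therefore zero. Reducing modulo $E$ gives
\[
\sum_{k=0}^{|S|}c_kf_w^{\,k}=0\qquad\text{in the field }\F_q[Y]/(E).
\]
So $f_w$ is a root of a fixed nonzero polynomial of degree at most $|S|$. Distinct assignments give distinct elements of this field.
\end{proof}

A \emph{seed} is a tuple $\sigma=(r_1,\ldots,r_s)\in\F_q^s$. The \emph{fingerprint} of $w$ under $\sigma$ is
\[
H_\sigma(w)=\bigl(H_{r_1}(w),\ldots,H_{r_s}(w)\bigr)\in\Lambda^s .
\]
It is additive by~\eqref{eq:additive}. Define the \emph{frontier} of $S$ by
\[
\Phi(S)=\{0,e_1,\ldots,e_p\}\cup\{w+e_j:w\in\Pi(S),\ j\in[p]\}.
\]
A seed $\sigma$ is \emph{good for $S$} if
\begin{enumerate}
\item[(a)] every $w\in\Phi(S)$ with $H_\sigma(w)\in S^s$ is popular, and
\item[(b)] $H_\sigma$ is injective on $\Pi(S)$.
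\end{enumerate}

\begin{lemma}[Most seeds are good]\label{lem:good}
If $|S|\le B$, then at least half of the seeds are good for $S$.
\end{lemma}
\begin{proof}
The sets $\Pi(S)$ and $\Phi(S)$ do not depend on the seed. By Lemma~\ref{lem:list}, $|\Pi(S)|\le B$, and so $|\Phi(S)|\le(p+1)(B+1)\le\theta h^d$. Choose $r_1,\ldots,r_s$ independently and uniformly.

For a fixed unpopular $w$, the probability that $H_\sigma(w)\in S^s$ is at most $\theta^{-s}$. Thus (a) fails with probability at most
\[
\theta h^d\cdot\theta^{-d^2}=\theta^{1-2d}\le1/4 .
\]
For $w\ne w'$, the polynomials $f_w$ and $f_{w'}$ agree at fewer than $p$ points. Their values are the first coordinates of the symbols of $w$ and $w'$. So the two fingerprints coincide with probability at most $(p/q)^s\le\theta^{-3d^2}$. Thus (b) fails with probability at most $B^2\theta^{-3d^2}\le\theta^{-d^2}\le1/4$.
\end{proof}

\subsection{Construction of the Networks}
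View a literal as a condition $w_i=\xi$, where $i\in[p]$ and $\xi\in\F_2$. For a seed $\sigma$, a \emph{name} $a\in\Lambda^s$ and such a literal, we define a network $T(\sigma,a,i,\xi)$. It has two poles $\alpha,\beta$ and one further vertex, called a \emph{state}, for each $y\in\Lambda^s$. There is a \emph{link}
\begin{itemize}
\item between $\alpha$ and the state $H_\sigma(\xi e_i)$;
\item between distinct states $y,y'$ whenever $y+y'=H_\sigma(e_j)$ for some $j\ne i$;
\item between the state $a$ and $\beta$.
\end{itemize}
Each link is a path with new inner vertices. A link between states $y$ and $y'$ has $2s$ edges, labelled by the $s$ entries of $y$ and the $s$ entries of $y'$. A link between a pole and a state has $s$ edges, labelled by the entries of that state. Consequently, all labels of a route belong to $S$ exactly when all states on it belong to $S^s$.

For a clause $C$, let $T(\sigma,a,C)$ be the parallel composition of the networks of its literals. Let $T(\sigma,a)$ be the series composition of $T(\sigma,a,C)$ over all clauses $C$. Finally, let $N_\sigma$ be the parallel composition of $T(\sigma,a)$ over all names $a$. Our system consists of the $M=q^s$ networks $N_\sigma$.

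\subsection{Gap Guarantee}
\begin{lemma}\label{lem:complete}
If $\varphi$ is satisfiable, then the system is a YES system.
\end{lemma}
\begin{proof}
Let $w$ satisfy $\varphi$. For each $i\in[p]$, start at $w_ie_i$ and add, in increasing order of $j$, the vectors $e_j$ with $j\ne i$ and $w_j=1$. This gives a sequence $X_i$ of at most $p$ assignments that ends at $w$. Let $S$ consist of all symbols of all assignments in $X_1,\ldots,X_p$. Then $|S|\le p^2q\le K$.

Fix a seed $\sigma$ and take the name $a=H_\sigma(w)$. In each clause choose a literal $(i,\xi)$ that $w$ satisfies. By additivity, consecutive members of $X_i$ have fingerprints that are equal or linked in $T(\sigma,a,i,\xi)$. The first fingerprint is $H_\sigma(\xi e_i)$ and the last is $a$. So this network has a route through at most $p$ states, all in $S^s$. That route has at most $2sp$ edges. Concatenating over the clauses gives a route of $N_\sigma$ with labels in $S$ and at most $2spm\le2p^4\le K$ edges.
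\end{proof}

\begin{lemma}[Lifting a route]\label{lem:lift}
Let $\sigma$ be good for $S$. If $S$ opens $T(\sigma,a,i,\xi)$, then there is a popular assignment $w$ with $H_\sigma(w)=a$ and $w_i=\xi$.
\end{lemma}
\begin{proof}
Take a route with all labels in $S$, and let $y^0,\ldots,y^k$ be its states in order from $\alpha$ to $\beta$. Then $y^0=H_\sigma(\xi e_i)$, $y^k=a$, and every $y^\ell$ lies in $S^s$. For $1\le\ell\le k$, choose $j_\ell\ne i$ with $y^\ell=y^{\ell-1}+H_\sigma(e_{j_\ell})$. The direction in which the link is traversed does not matter, since the characteristic is two. Define
\[
w^0=\xi e_i,\qquad w^\ell=w^{\ell-1}+e_{j_\ell}.
\]
By additivity, $H_\sigma(w^\ell)=y^\ell\in S^s$ for every $\ell$.

The assignment $w^0$ lies in $\Phi(S)$, so it is popular by (a). If $w^{\ell-1}$ is popular, then $w^\ell$ lies in $\Phi(S)$, and it is popular by (a) as well. Hence $w=w^k$ is popular. Its fingerprint is $a$, and no step changed its $i$th coordinate.
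\end{proof}

\begin{lemma}\label{lem:sound}
If $\varphi$ is unsatisfiable, then the system is a NO system.
\end{lemma}
\begin{proof}
Let $|S|\le B$. By Lemma~\ref{lem:good}, it suffices to show that $S$ does not open $N_\sigma$ when $\sigma$ is good for $S$. Suppose that it does. Then there is one name $a$ such that $S$ opens $T(\sigma,a,C)$ for every clause $C$. By Lemma~\ref{lem:lift}, each clause $C$ is satisfied by a popular assignment $w^C$ with $H_\sigma(w^C)=a$. By (b), all these assignments are equal. So $\varphi$ is satisfiable, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:system}]
Lemmas~\ref{lem:complete} and~\ref{lem:sound} give the two cases, and~\eqref{eq:relations} gives the bounds on $K$ and $B$. There are $q^s$ seeds, $L^s$ names and at most $3m$ occurrences of literals. Each network $T(\sigma,a,i,\xi)$ has size $O(spL^s)$. The total size is $L^{O(d^2)}=p^{O(d^4)}$. The construction only enumerates these objects and evaluates fingerprints, so it takes deterministic polynomial time for fixed $d$.
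\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:label}]
Take the series composition of the system from Theorem~\ref{thm:system}. If $\varphi$ is satisfiable, it has a route with at most $K\le L^\eps$ labels. Otherwise no set of at most $B$ labels opens all its members, so every route has more than $B\ge L^{1-\eps}$ labels.
\end{proof}

\section{Hardness within $t^{1/2-\eps}$}\label{sec:hardness}
\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Apply Theorem~\ref{thm:system} with $\eps/2$ in place of $\eps$. Then $L\le B^2$, and hence $K\le L^{\eps/2}\le B^\eps$. By adding unused variables to $\varphi$, we may assume that $B^\eps>30$.

Theorem~\ref{thm:reduction} gives a simple unweighted graph $G'$ with $20B^2\le t\le25B^2$. Its size is polynomial in $L$, and therefore both in $t$ and in the size of $\varphi$. Moreover,
\[
t^{1/2-\eps}\cdot6KW\le5B^{1-2\eps}\cdot6B^\eps W=30B^{1-\eps}W<BW.
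\]
If $\varphi$ is satisfiable, a $t^{1/2-\eps}$-approximation thus finds a connected multiway cut of cost less than $BW$. If $\varphi$ is unsatisfiable, every connected multiway cut costs more than $BW$. Comparing the cost of the output with $BW$ decides 3SAT.
\end{proof}

\paragraph{AI Disclosure.}
The results and the text of this paper were produced by an AI system.

\appendix
\section{Omitted Proofs}
\subsection{Corollary~\ref{cor:others}}\label{app:cor}
Let $N$ be an instance from Theorem~\ref{thm:label}, and let $\mu$ be its optimum, so $1\le\mu\le L$. Each reduction below takes polynomial time. It preserves $\mu$ exactly or, after scaling, within a factor of two. Since $N$ has size polynomial in $L$, the corollary follows; for its second assertion, use Theorem~\ref{thm:label} with $\eps=1/4$. Reductions of these kinds appear in~\cite{KSTW,Chen,CNW,CJPP}.

\paragraph{Monotone circuits.}
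Take an input $x_\lambda$ for each label $\lambda$. Let $g_{v,0}$ be true for the first pole and false for every other vertex $v$. Writing $\lambda(uv)$ for the label of the edge $uv$, put
\[
g_{v,k+1}=g_{v,k}\vee\bigvee_{uv\in E(N)}\bigl(g_{u,k}\wedge x_{\lambda(uv)}\bigr).
\]
The output is $g_{v,|V(N)|}$ for the second pole $v$. This circuit accepts exactly the sets that open $N$. Its function is not constant, so we may remove all constants and give every gate two distinct predecessors. Below, a \emph{node} is an input or a gate of this circuit.

\paragraph{Minimum Horn deletion.}
Here we delete the fewest clauses from a list of Horn clauses to make it satisfiable. For each node $g$ take a variable $y_g$, read as ``$g$ is false''. For $g=a\wedge b$, include $y_a\to y_g$ and $y_b\to y_g$. For $g=a\vee b$, include $y_a\wedge y_b\to y_g$. For the output $g$, include $\neg y_g$. Repeat each of these clauses $L+1$ times. Finally, include the unit clause $y_x$ once for each input $x$.

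Deleting the last $L$ clauses is feasible, so an optimal solution deletes no others. After we delete the clauses of a set $S$ of inputs, the implications force $y_g$ exactly for the nodes $g$ that are false under $S$. The remaining list is thus satisfiable if and only if the circuit accepts $S$. The optimum is $\mu$.

\paragraph{Target set selection.}
Each vertex of an undirected graph has a threshold, and it becomes active once that many of its neighbors are active. We seek the smallest initially active set that eventually activates all vertices.

We first build a directed instance, in which only in-neighbors count. Take $L$ copies of each node, and one more vertex $v_\lambda$ for each label. A copy of $x_\lambda$ has threshold $1$ and the single in-neighbor $v_\lambda$. A copy of a gate has all $2L$ copies of its predecessors as in-neighbors; its threshold is $L$ for OR and $2L$ for AND. Each $v_\lambda$ has threshold $L$, and its in-neighbors are the copies of the output.

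If the circuit accepts $S$, then $\{v_\lambda:\lambda\in S\}$ activates all copies of the output, then all $v_\lambda$, and then everything. Conversely, let $X$ be a set of fewer than $\mu$ vertices. The circuit rejects $S=\{\lambda:v_\lambda\in X\}$. Consider the union of $X$ with all copies of the nodes that are true under $S$. It contains fewer than $L$ copies of false nodes, so it activates no further vertex. It also misses some $v_\lambda$. Thus the directed optimum is $\mu$.

Now replace every arc from $u$ to $v$ by Chen's one-way gadget~\cite{Chen}. This is a four-cycle $a,b,c,b'$ together with the edges $ua$ and $cv$. The vertex $c$ has threshold $2$, and $a,b,b'$ have threshold $1$. An active $u$ activates the whole gadget, so an initial vertex inside the gadget can be replaced by $u$. A gadget without initial vertices stays inactive until $u$ is active. The undirected instance therefore has the same optimum.

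\paragraph{Secluded path.}
Here we seek a path between two given vertices whose closed neighborhood is smallest. Subdivide each edge of $N$ by a gate as in Section~\ref{sec:simple}, and let $D$ be the resulting number of vertices. For each label, add $D$ \emph{guards} adjacent to all gates with this label. Attach $LD$ new leaves to each guard.

A path between the poles that visits a guard has more than $LD$ vertices in its closed neighborhood. Any other such path corresponds to a route of $N$. If this route has $k$ labels, the closed neighborhood has between $kD$ and $(k+1)D$ vertices. The optimum thus lies between $\mu D$ and $2\mu D$.\qed

\begin{thebibliography}{99}
\small
\bibitem{ABMP} M. Alekhnovich, S. Buss, S. Moran, and T. Pitassi. Minimum propositional proof length is NP-hard to linearly approximate. \emph{J. Symbolic Logic} 66, 2001.
\bibitem{ACKMT} S. Atalig, M. Chrobak, P. Kolman, C. Mathieu, and H. R. Tiwary. Algorithms for connected multicuts of weighted trees. arXiv:2610.24886, 2026.
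\bibitem{ACKT} S. Atalig, M. Chrobak, P. Kolman, and H. R. Tiwary. Sublinear approximations for spanning tree congestion. arXiv:2611.06209, 2026.
\bibitem{BFK} N. Bansal, U. Feige, R. Krauthgamer, K. Makarychev, V. Nagarajan, J. Naor, and R. Schwartz. Min-max graph partitioning and small set expansion. \emph{SIAM J. Comput.} 43, 2014.
\bibitem{CDKM} R. D. Carr, S. Doddi, G. Konjevod, and M. Marathe. On the red-blue set cover problem. In \emph{SODA}, 2000.
\bibitem{CW} J. L. Carter and M. N. Wegman. Universal classes of hash functions. \emph{J. Comput. Syst. Sci.} 18, 1979.
\bibitem{CNW} M. Charikar, Y. Naamad, and A. Wirth. On approximating target set selection. In \emph{APPROX/RANDOM}, 2016.
\bibitem{CJPP} S. Chechik, M. P. Johnson, M. Parter, and D. Peleg. Secluded connectivity problems. \emph{Algorithmica} 79, 2017.
\bibitem{Chen} N. Chen. On the approximability of influence in social networks. \emph{SIAM J. Discrete Math.} 23, 2009.
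\bibitem{Cheraghchi} M. Cheraghchi. \emph{Applications of Derandomization Theory in Coding}. PhD thesis, EPFL, 2010.
\bibitem{DHK} I. Dinur, P. Harsha, and G. Kindler. Polynomially low error PCPs with polyloglog $n$ queries via modular composition. In \emph{STOC}, 2015.
\bibitem{DS} I. Dinur and S. Safra. On the hardness of approximating label-cover. \emph{Inf. Process. Lett.} 89, 2004.
\bibitem{FHRV} M. R. Fellows, D. Hermelin, F. Rosamond, and S. Vialette. On the parameterized complexity of multiple-interval graph problems. \emph{Theor. Comput. Sci.} 410, 2009.
\bibitem{GL} O. Goldreich and L. A. Levin. A hard-core predicate for all one-way functions. In \emph{STOC}, 1989.
\bibitem{GUV} V. Guruswami, C. Umans, and S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM} 56, 2009.
\bibitem{HMS} R. Hassin, J. Monnot, and D. Segev. Approximation algorithms and hardness results for labeled connectivity problems. \emph{J. Comb. Optim.} 14, 2007.
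\bibitem{HH} D E. Hershkowitz and R. Z. Huang. Flows in high degree places: Sublinear spanning tree congestion. arXiv:2611.12827, 2026.
\bibitem{Hirahara} S. Hirahara. NP-hardness of learning programs and partial MCSP. In \emph{FOCS}, 2022.
\bibitem{KSTW} S. Khanna, M. Sudan, L. Trevisan, and D. P. Williamson. The approximability of constraint satisfaction problems. \emph{SIAM J. Comput.} 30, 2001.
\bibitem{KT} P. Kolman and H. R. Tiwary. Min-max connected multiway cut. arXiv:2602.13861, 2026.
\bibitem{KM} E. Kushilevitz and Y. Mansour. Learning decision trees using the Fourier spectrum. \emph{SIAM J. Comput.} 22, 1993.
\bibitem{Marx} D. Marx. Completely inapproximable monotone and antimonotone parameterized problems. \emph{J. Comput. Syst. Sci.} 79, 2013.
\bibitem{OpenAI} OpenAI. Ten advances in mathematics and theoretical computer science. Preprint, 2026.
\bibitem{PV} F. Parvaresh and A. Vardy. Correcting errors beyond the Guruswami--Sudan radius in polynomial time. In \emph{FOCS}, 2005.
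\bibitem{Shoup} V. Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.} 54, 1990.
\bibitem{Umans} C. Umans. Hardness of approximating $\Sigma_2^p$ minimization problems. In \emph{FOCS}, 1999.
\end{thebibliography}
\end{document}
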